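\documentclass[11pt]{article}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{theoremone}{Theorem 1}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Fp}{\mathbb F_p}
\newcommand{\WW}{\mathbb W}
\newcommand{\EE}{\mathbb E}
\newcommand{\cO}{\mathcal O}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\cH}{\mathcal H}
\newcommand{\cG}{\mathcal G}
\newcommand{\cM}{\mathcal M}
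\newcommand{\cX}{\mathcal X}
\newcommand{\cD}{\mathcal D}
\newcommand{\fu}{\mathfrak u}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fD}{\mathfrak D}
\newcommand{\bl}{\bullet}
\newcommand{\lam}{\lambda}
\newcommand{\CE}{\mathrm{CE}}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\diff}{\mathrm{diff}}
\newcommand{\Fil}{\mathrm{Fil}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\MW}{{}^{M}W}
\newcommand{\ext}{{\textstyle\bigwedge}}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\GL}{GL}

\title{Hodge degeneration for Shimura varieties\\ via differentiation of vector groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The theorem of Deligne and Illusie, and its extensions to coefficients, decompose de Rham complexes in characteristic $p$ when $p$ is large compared with the dimension. We remove the dimension from this hypothesis for Shimura varieties of Hodge type with good reduction. For every weight in the lowest alcove, the de Rham complex decomposes, the Hodge spectral sequence degenerates, and Kodaira--Akizuki--Nakano vanishing holds. For constant coefficients it suffices that the odd prime $p$ be at least the Coxeter number. In particular, mod $p$ Siegel cusp forms of genus $g$ and weight at least $g+2$ lift to characteristic zero when $p>2g$; the previous bound was $p\geq g(g+1)/2$. The proof maps the cosimplicial cochains of the tangent bundle, viewed as a group, to the de Rham complex. Locally this map is differentiation, and a PBW filtration shows that differentiation has an equivariant section.
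\end{abstract}

\tableofcontents

\section{Introduction}

A Shimura variety of Hodge type parametrizes abelian varieties with extra structure prescribed by a reductive group $G$. Let $p$ be an odd prime at which the level is hyperspecial. Let $X$ be the special fiber, over $k=\overline{\mathbb F}_p$, of a smooth toroidal compactification, with boundary $D$ and dimension $d$. Each dominant weight $\lam$ of $G$ gives a filtered bundle $\cV_\lam$ on $X$ with a logarithmic connection. Each dominant weight $\nu$ of the Levi subgroup $M$ of the Hodge parabolic gives an automorphic vector bundle $\cW_\nu$. In characteristic zero, the de Rham cohomology of $\cV_\lam$ is the sum of the shifted coherent cohomologies of the bundles $\cW_{w\cdot\lam}$, where $w$ runs through the set $\MW$ of Kostant representatives \cite[Ch.~VI]{FC}.

The known proofs of this statement in characteristic $p$ have two halves. The first is Kostant's theorem, which holds \cite{FP,PT,UGA} whenever $\lam$ is \textbf{small}:
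\begin{equation}\label{eq:small}
\lam \text{ is dominant, and } \langle\lam+\rho,\alpha^\vee\rangle<p \text{ for every positive root }\alpha .
\end{equation}
The second is the decomposition theorem of P.~Deligne and L.~Illusie \cite{DI}, in the versions with coefficients due to G.~Faltings \cite{Fal}, Illusie \cite{Ill}, and A.~Ogus and V.~Vologodsky \cite{OV}. Up to borderline cases, this half requires
\begin{equation}\label{eq:old}
d+n(\lam)<p,
\end{equation}
where $n(\lam)$ is the length of the Hodge filtration of $\cV_\lam$. Condition \eqref{eq:old} is usually far stronger than \eqref{eq:small}. It is inherited by the work of A.~Mokrane and J.~Tilouine \cite{MT}, M.~Dimitrov \cite{Dim}, and K.-W.~Lan and J.~Suh \cite{LS1,LS2,LS3} on torsion in the cohomology of Shimura varieties.

Deligne and Illusie asked whether their bound on the dimension can be dropped, and A.~Petrov \cite{Pet} showed that in general it cannot. For Shimura varieties the question remains, and a satisfactory answer should have the following features:
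\begin{itemize}
\item \textbf{independence of the dimension}: the bound on $p$ should depend only on the root system and the weight;
\item \textbf{coefficients}: every small weight should be allowed;
\item \textbf{boundary}: non-compact varieties and compact supports should be included;
\item \textbf{vanishing}: the result should be strong enough to imply Kodaira-type theorems.
\end{itemize}
For constant coefficients, P.~Achinger and Suh \cite{AS} treat cotangent bundles that are sums of bundles of rank less than $p$. We know of no earlier result that covers, for instance, the Siegel varieties of dimension much larger than $p$.

We give an answer with all four features. Our view of differentiation follows C.~Rogers' work on higher Lie groups \cite{Rog}, which builds on that of J.~Pridham \cite{Pri}. There a group is replaced by its simplicial coalgebra of distributions, or dually by a cosimplicial algebra of functions. The Chevalley--Eilenberg algebra is extracted from this cosimplicial algebra, and is controlled by a PBW basis in which every structure map but the zeroth coface is linear. We apply the classical van Est map in characteristic $p$, to the tangent bundle of $X$ regarded as a group.

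In the statement, $F$ is the absolute Frobenius, and $\sigma$ is the finite-order permutation of the small weights given by the $\Fp$-structure of $G$. It is trivial when $G$ is split.

\begin{theoremone}[Thm.~\ref{thm:main}]
Let $\lam$ be a small weight.
\begin{enumerate}
\item In the derived category of $\cO_X$-modules,
\[
F_*\,\dR(\cV_{\sigma\lam})\;\simeq\;\bigoplus_{w\in\MW}\cW_{w\cdot\lam}[-\ell(w)].
\]
\item The Hodge spectral sequence
\[
\bigoplus_{w\in\MW}H^{m-\ell(w)}(X,\cW_{w\cdot\lam})\;\Longrightarrow\;H^m_{\dR}(X,\cV_\lam)
\]
degenerates at its first page. So does its twist by $\cO(-D)$.
\item Let $L$ be a line bundle such that $L-\Delta$ is ample for some $\Q$-divisor $\Delta$ supported on $D$ with coefficients in $[0,1)$. Then
\[
H^j(X,\cW_{w\cdot\lam}\otimes L^{-1})=0\qquad\text{whenever } j+\ell(w)<d.
\]
\end{enumerate}
\end{theoremone}

\subsection{The size of the bound}
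The weight $0$ is small exactly when $p\geq h$, where $h$ is the largest Coxeter number of a simple factor of $G_k$. The two conditions compare as follows.
\begin{center}
\begin{tabular}{l|l|l}
 & condition \eqref{eq:old} & condition \eqref{eq:small}\\ \hline
Siegel, genus $g\geq2$ & $p>\tfrac12g(g+1)+\lam_1+\dots+\lam_g$ & $p>2g-1+\lam_1+\lam_2$\\
signature $(a,b)$, $\lam=0$ & $p>ab$ & $p\geq a+b$\\
Hilbert & $p>\sum_\tau(\lam_\tau+1)$ & $p>\max_\tau(\lam_\tau+1)$
\end{tabular}
\end{center}
Thus quadratic bounds become linear, and the degree of the base field plays no role. Consequences for torsion and for lifting cusp forms are given in Sec.~\ref{sec:cons}.

Example \ref{ex:sharp} shows that degeneration can fail when $\langle\lam+\rho,\alpha^\vee\rangle=p+1$. We do not decide the intermediate case of the wall $\langle\lam+\rho,\alpha^\vee\rangle=p$, nor the case of constant coefficients with $p<h$. We also do not treat Betti cohomology.

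\subsection{The obstruction-theoretic point of view}
V.~Drinfeld and B.~Bhatt--J.~Lurie \cite{BL} showed that the de Rham complex of a liftable variety is graded by $\Z/p$. Hence only degrees congruent modulo $p$ can interact. Petrov \cite{Pet} computed the first such interaction from the structure of the de Rham complex as a cosimplicial commutative algebra. His formula involves the extension class of the derived symmetric power $\Sym^p(\Omega^1[-1])$.

For constant coefficients, our comparison map $\Phi$ is a form of the map from the derived symmetric algebra that he uses. We add two things: a version of $\Phi$ with coefficients of arbitrary level, and a proof that on a Shimura variety all the relevant extensions split, in every degree.

\subsection{Extending to other varieties}
The case of constant coefficients uses only the structure group of the tangent bundle. For example, the de Rham complex of a variety liftable modulo $p^2$ decomposes if $\Omega^1$ is a tensor product of bundles of ranks $a$ and $b$ with $a+b\leq p$. See Cor.~\ref{cor:constant}.

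\subsection{Summary of the paper}
\paragraph{Differentiation.} In Sec.~\ref{sec:diff} we consider a module $E$ over a vector group $T$, and the differentiation map from its normalized cochains to its Chevalley--Eilenberg complex. In characteristic $p$ this is not a quasi-isomorphism. The PBW filtration expresses the defect through Frobenius twists (Prop.~\ref{prop:pbw}). For the unipotent radical of a minuscule parabolic and a small weight, the defect lies in other blocks of the Levi subgroup. Differentiation therefore has an equivariant derived section (Thm.~\ref{thm:section}).

\paragraph{De Rham complexes.} In Sec.~\ref{sec:dR} we let $T$ be the tangent bundle of a liftable variety. We map the cochains of $E$ to the de Rham complex of its inverse Cartier transform, and show that locally this map is differentiation (Prop.~\ref{prop:local}). Any section of differentiation then yields a decomposition (Thm.~\ref{thm:criterion}).

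\paragraph{Shimura varieties.} In Sec.~\ref{sec:shimura} we identify $\cV_{\sigma\lam}$ with the inverse Cartier transform of $\gr\cV_\lam$, and prove Theorem 1.

\subsection{Notation and conventions}
Throughout, $p$ is odd, $k=\overline{\mathbb F}_p$, and $\WW$ is the ring of Witt vectors of $k$. Differential forms and connections have logarithmic poles along the given divisor, and $\Omega^q$ means $\Omega^q(\log D)$. We write $\dR(N)$ for the de Rham complex of a connection $N$, and $H^m_\dR$ for its hypercohomology. Representations of algebraic groups are rational. The $i$th Frobenius twist of $N$ is $N^{(i)}$. The results from modular representation theory that we use are stated in Appendix \ref{app:rep}.

\section{Differentiation of vector groups}\label{sec:diff}

\subsection{Distributions and Higgs fields}
Let $Y$ be a $k$-scheme and $\Omega$ a vector bundle on $Y$. Let $T=\Spec\Sym\Omega$, an additive group scheme over $Y$, and let $I\subset\cO(T)=\Sym\Omega$ be the augmentation ideal. A \textbf{$T$-module} is a quasi-coherent sheaf $E$ with a coaction $c\colon E\to\cO(T)\otimes E$. Write $c=\sum_{j\ge0}c_j$, with $c_j$ taking values in $\Sym^j\Omega\otimes E$.

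The \textbf{Higgs field} of $E$ is $\theta=c_1$. In a local basis $\xi_a$ of $\Omega$, write $\theta=\sum_a\xi_a\otimes\theta_a$. Since $T$ is commutative, the $\theta_a$ commute with one another and with $T$. Coassociativity gives
\begin{equation}\label{eq:derivative}
(\partial/\partial\xi_a\otimes1)\circ c=c\circ\theta_a .
\end{equation}
The Chevalley--Eilenberg complex, or Higgs complex, of $E$ is
\[
\CE(E)=\ext^\bl\Omega\otimes E,\qquad \eta\otimes e\longmapsto\sum_a\xi_a\wedge\eta\otimes\theta_ae .
\]

The coaction is an action of the algebra of distributions of $T$, which is the divided power algebra on $\Omega^\vee$. The Higgs field records only the action of the enveloping algebra $\Sym\Omega^\vee$. In characteristic zero these two algebras agree, by the theorem of Cartier on which \cite{Rog} is based. Here they do not, and it is important to keep the whole coaction.

\subsection{The differentiation map}
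The functions on the nerve of $T$ with values in $E$ form a cosimplicial sheaf $\cO(T)^{\otimes\bl}\otimes E$. Its normalization is $N^r(E)=I^{\otimes r}\otimes E$. All cofaces except the zeroth are induced by linear maps between powers of $T$, and the zeroth is the coaction. So the linear coordinates on $T$ play the role of a PBW basis in the sense of \cite{Rog}.

Grade $N^\bl(E)$ by polynomial degree. Its differential is then
\begin{equation}\label{eq:delta}
\delta=\delta_0+\delta_1+\delta_2+\cdots,
\end{equation}
where $\delta_j$ raises the polynomial degree by $j$. Here $\delta_0$ is the differential for the trivial action on $E$. For $j\geq1$, the map $\delta_j$ applies $c_j$ to $E$ and places the resulting function in front.

\begin{definition}
The \textbf{differentiation map} $\diff\colon N^\bl(E)\to\CE(E)$ is
\[
f_1\otimes\dots\otimes f_r\otimes e\longmapsto\bar f_1\wedge\dots\wedge\bar f_r\otimes e,
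\]
where $\bar f\in\Omega$ is the linear term of $f\in I$.
\end{definition}

This is the van Est map, written as a quotient of the normalized cochains as in \cite{CdH}. For trivial coefficients in characteristic zero, its target is the value of Pridham's functor $D^*$ used in \cite{Rog}.

\begin{lemma}
The map $\diff$ is a morphism of complexes, natural in $E$.
\end{lemma}
\begin{proof}
For $f\in I$, the bilinear part of $f(s+t)-f(s)-f(t)$ is a sum of tensors $\xi\otimes\xi'+\xi'\otimes\xi$, which vanish in $\ext^2\Omega$. Hence $\diff\circ\delta_0=0$. For $j\geq2$ the function supplied by $c_j$ has no linear term, so $\diff\circ\delta_j=0$. Finally, $\diff\circ\delta_1$ is $\diff$ followed by the differential of $\CE(E)$.
\end{proof}

\subsection{The PBW filtration}\label{sec:pbw}
For the rest of Sec.~\ref{sec:diff}, let $Y=\Spec k$. Let $G$ be a connected reductive group with a minuscule cocharacter $\mu$, so that $\fg=\fg_{-1}\oplus\fg_0\oplus\fg_1$. Let $M$ be the centralizer of $\mu$. Let $U$ be the unipotent subgroup with Lie algebra $\fu=\fg_{-1}$ that is generated by root subgroups. It is $M$-equivariantly isomorphic to the vector group $\fu$.

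Fix a maximal torus of $M$, and a system of positive roots containing the roots of $U$. For a finite-dimensional representation $V$ of $G$, we write $N^\bl(U,V)$ and $\CE(\fu,V)$ for the complexes above. They are complexes of $M$-modules.

By \ref{A:vector}, we have $H^*(U,k)=\ext\fu^*\otimes R$, where
\[
R=\ext\Bigl(\bigoplus_{i\geq1}\fu^{*(i)}\Bigr)\otimes\Sym\Bigl(\bigoplus_{i\geq1}\fu^{*(i)}\Bigr).
\]
Write $R=k\oplus R_+$, with $R_+$ the augmentation ideal. The next proposition is a case of a spectral sequence of E.~Friedlander and B.~Parshall \cite{FP}. We include the proof because we need its compatibility with $\diff$.

\begin{proposition}\label{prop:pbw}
Filter $N^\bl(U,V)$ by polynomial degree and $\CE(\fu,V)$ by exterior degree. These filtrations are $M$-stable and are finite on each weight space of $\mu$. The map $\diff$ preserves them, and on the second pages of the associated spectral sequences it is the projection
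\[
H^*(\fu,V)\otimes R\longrightarrow H^*(\fu,V)
\]
with kernel $H^*(\fu,V)\otimes R_+$.
\end{proposition}
\begin{proof}
Both filtrations are decreasing: the $s$th step consists of the terms of degree at least $s$. Polynomials of degree $s$ on a power of $U$ have $\mu$-weight $s$, and $V$ has finitely many weights. This gives finiteness. The map $\diff$ kills each homogeneous cochain whose polynomial degree exceeds its cohomological degree, and it preserves the degree of the others. Hence it is filtered.

By \eqref{eq:delta}, the first page for $N^\bl(U,V)$ is $H^*(U,k)\otimes V$. Its differential is induced by $\delta_1$, so it is left multiplication by $\sum_a\xi_a\otimes\theta_a$, where $\xi_a\in\fu^*\subset H^1(U,k)$. The first page is therefore the complex $\CE(\fu,V)\otimes R$, with zero differential on $R$. The first page for $\CE(\fu,V)$ is that complex itself.

The map $\diff$ sends a cup product of linear functions to their wedge product. Each generator of $R$ has polynomial degree at least $p$ and cohomological degree at most $2$. Since $p>2$, the map $\diff$ kills $\CE(\fu,V)\otimes R_+$. Passing to cohomology gives the assertion.
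\end{proof}

\subsection{Small weights}
Let $\Phi_M\subset\Phi_G$ be the root systems and $W_M\subset W$ the Weyl groups. Let $\MW$ be the set of representatives of minimal length for $W_M\backslash W$, and put $w\cdot\lam=w(\lam+\rho)-\rho$. The simple modules of $G$ and $M$ are denoted by $L(\lam)$ and $L_M(\nu)$. Two weights are \textbf{linked} if they lie in one orbit of $W_M\ltimes p\Z\Phi_M$ under the dot action.

\begin{lemma}\label{lem:link}
Let $\lam$ be small, let $w,w'\in\MW$, and let $\beta\in\Z\Phi_G$. If $w\cdot\lam$ is linked to $w'\cdot\lam+p\beta$, then $w=w'$ and $\langle\beta,\mu\rangle=0$.
\end{lemma}
\begin{proof}
There are $x\in W_M$ and $\gamma\in\Z\Phi_M$ such that
\[
w(\lam+\rho)=xw'(\lam+\rho)+p(x\beta+\gamma).
\]
So the element $v\mapsto w^{-1}xw'v+pw^{-1}(x\beta+\gamma)$ of $W\ltimes p\Z\Phi_G$ fixes $\lam+\rho$. This group acts simply transitively on alcoves, and $\lam+\rho$ lies in the interior of an alcove by \eqref{eq:small}. Hence $w=xw'$ and $x\beta+\gamma=0$. The first equality forces $w=w'$ and $x=1$. The second then gives $\beta\in\Z\Phi_M$, so $\langle\beta,\mu\rangle=0$.
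\end{proof}

\begin{theorem}\label{thm:section}
Let $\lam$ be small and $V=L(\lam)$.
\begin{enumerate}
\item There is an $M$-stable subcomplex $S\subset N^\bl(U,V)$ such that $\diff\colon S\to\CE(\fu,V)$ is a quasi-isomorphism.
\item In the derived category of $M$-modules, $\CE(\fu,V)\simeq\bigoplus_{w\in\MW}L_M(w\cdot\lam)[-\ell(w)]$.
\end{enumerate}
\end{theorem}
\begin{proof}
Let $\pr_w$ be the projection of an $M$-module onto its summand for the linkage class of $w\cdot\lam$, as in \ref{A:link}. These classes are distinct, by Lemma \ref{lem:link} with $\beta=0$. Put $\pr=\bigoplus_w\pr_w$.

By Kostant's theorem \ref{A:kostant}, the inclusion $\pr\,\CE(\fu,V)\subset\CE(\fu,V)$ is a quasi-isomorphism. Moreover, the only cohomology of $\pr_w\CE(\fu,V)$ is $L_M(w\cdot\lam)$, in degree $\ell(w)$. This proves (2).

For (1), set $S=\pr\,N^\bl(U,V)$. The functor $\pr$ is exact, so it commutes with the spectral sequences of Prop.~\ref{prop:pbw}. It is therefore enough to prove that
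\[
\pr\bigl(L_M(w'\cdot\lam)\otimes R_+\bigr)=0\qquad\text{for all }w'\in\MW.
\]

The module $R_+$ is a direct sum of Frobenius twists of finite-dimensional modules. The weights of these modules are nonempty sums of weights of $\fu^*$. So each composition factor of $R_+$ has the form $L_M(\beta)^{(1)}$, with $\beta\in\Z\Phi_G$ and $\langle\beta,\mu\rangle>0$.

For a simple root $\alpha$ of $M$, we have $0<\langle w'(\lam+\rho),\alpha^\vee\rangle<p$. Hence $w'\cdot\lam$ is restricted for $M$. Steinberg's theorem \ref{A:steinberg} gives
\[
L_M(w'\cdot\lam)\otimes L_M(\beta)^{(1)}\cong L_M(w'\cdot\lam+p\beta).
\]
By Lemma \ref{lem:link}, this highest weight is not linked to any $w\cdot\lam$.
\end{proof}

\section{Differentiation and the de Rham complex}\label{sec:dR}
In this section, $X$ is any smooth $k$-variety with a strict normal crossings divisor $D$, and we fix a lift $(\tilde X,\tilde D)$ over $\WW/p^2$. We apply Sec.~\ref{sec:diff} with $Y=X$ and $\Omega=\Omega^1$. Thus $T$ is the logarithmic tangent bundle.

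\subsection{Frobenius lifts}
We recall the following from \cite[\S\S2, 4.2]{DI} and \cite[\S\S9--10]{EV}. The variety $X$ is covered by affine opens $X_i$ whose lifts admit Frobenius lifts $\tilde F_i$ that pull each component of $\tilde D$ back to its $p$th multiple. They give $\cO_X$-linear maps
\[
\zeta_i=\tilde F_i^*/p\colon\ \Omega^1\to F_*\Omega^1,\qquad h_{ij}\colon\ \Omega^1\to F_*\cO_X
\]
over $X_i$ and $X_i\cap X_j$ respectively, where $h_{ij}(dx)=(\tilde F_j^*\tilde x-\tilde F_i^*\tilde x)/p$. These satisfy
\begin{equation}\label{eq:cocycle}
d\circ\zeta_i=0,\qquad h_{ij}+h_{jl}=h_{il},\qquad d\circ h_{ij}=\zeta_j-\zeta_i .
\end{equation}
The exterior powers of $\zeta_i$ induce the inverse Cartier isomorphism from $\Omega^q$ to the $q$th cohomology sheaf of $F_*\Omega^\bl$.

\subsection{The inverse Cartier transform}
The following is the transform of Ogus and Vologodsky \cite{OV} for modules over the divided power algebra. We present it by gluing, as G.~Lan, M.~Sheng and K.~Zuo do in \cite{LSZ}. The action of $T$ replaces the exponential of the Higgs field, so no bound on the order of nilpotence is needed.

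\begin{construction}\label{con:cartier}
Let $E$ be a $T$-module. Over $X_i$, give $F^*E$ the connection determined by
\[
\nabla_i(F^*e)=\sum_a\zeta_i(\xi_a)\otimes F^*(\theta_ae).
\]
It is integrable, because the forms $\zeta_i(\xi_a)$ are closed and the $\theta_a$ commute.

The map $h_{ij}$ is a section of $F^*T$. Let $g_{ij}$ be its action on $F^*E$. Explicitly, $g_{ij}(F^*e)$ is obtained from $c(e)$ by substituting $h_{ij}(\xi_a)$ for $\xi_a$ and raising the coefficients to the $p$th power. Then $g_{ij}g_{jl}=g_{il}$. By the chain rule, \eqref{eq:derivative} and \eqref{eq:cocycle},
\[
\nabla_i\,g_{ij}(F^*e)=\sum_a\bigl(dh_{ij}(\xi_a)+\zeta_i(\xi_a)\bigr)\otimes g_{ij}F^*(\theta_ae)=g_{ij}\nabla_j(F^*e).
\]
Let $C^{-1}(E)$ be the connection whose sections are the families $(u_i)$ with $u_i=g_{ij}u_j$. Put
\[
\fD(E)=F_*\,\dR\bigl(C^{-1}(E)\bigr).
\]
\end{construction}

Since $F$ is finite and flat, $\fD$ is an exact functor from $T$-modules to complexes of quasi-coherent sheaves. If $e$ is $T$-invariant, then $F^*e$ is horizontal and is fixed by every $g_{ij}$. We obtain a natural morphism of complexes
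\begin{equation}\label{eq:inv}
E^T\longrightarrow\fD(E).
\end{equation}
Over $X_i$ it extends to the natural morphism of complexes
\[
\zeta_{i,E}\colon\CE(E)\longrightarrow\fD(E),\qquad\eta\otimes e\longmapsto\zeta_i(\eta)\otimes F^*e.
\]
These local morphisms do not glue in general.

Call $E$ \textbf{unipotent} if it has a finite filtration by submodules whose quotients are vector bundles with trivial action.

\begin{lemma}\label{lem:cartier}
If $E$ is unipotent, then $\zeta_{i,E}$ is a quasi-isomorphism, and the residues of $C^{-1}(E)$ along $D$ are nilpotent.
\end{lemma}
\begin{proof}
By exactness, we may assume that $E$ is a vector bundle with trivial action. Then $\zeta_{i,E}$ is the tensor product of $E$ with the Cartier quasi-isomorphism. Also $C^{-1}(E)$ is $F^*E$ with its canonical connection, which has no residues.
\end{proof}

\subsection{The comparison map}
Let $E\to J^\bl(E)$ be the standard resolution by homogeneous cochains, with $J^r(E)=\cO(T)^{\otimes(r+1)}\otimes E$ \cite[I.4.15]{Jan}. Its complex of invariants is the complex of all cochains of $T$ with values in $E$, which contains $N^\bl(E)$ as a quasi-isomorphic subcomplex. Applying \eqref{eq:inv} to each $J^r(E)$ gives natural morphisms
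\begin{equation}\label{eq:roof}
N^\bl(E)\longrightarrow\Tot\fD\bigl(J^\bl(E)\bigr)\longleftarrow\fD(E).
\end{equation}
The right-hand arrow is a quasi-isomorphism, because $\fD$ is exact. Hence \eqref{eq:roof} defines a morphism
\[
\Phi_E\colon N^\bl(E)\longrightarrow\fD(E)
\]
in the derived category. Unlike $\zeta_{i,E}$, it is defined on all of $X$.

\begin{proposition}\label{prop:local}
Over $X_i$, the morphisms $\Phi_E$ and $\zeta_{i,E}\circ\diff$ induce the same map on cohomology sheaves.
\end{proposition}
\begin{proof}
Work in the abelian category of $T$-modules on the affine scheme $X_i$. The three complexes in \eqref{eq:roof}, and the complex $\CE(E)$, are exact functors of $E$. All the maps between them are natural. So both maps in the statement are morphisms of $\delta$-functors
\[
H^*\bigl(N^\bl(-)\bigr)\longrightarrow H^*\bigl(\fD(-)\bigr).
\]
In degree zero, both equal \eqref{eq:inv}.

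The coaction embeds $E$ in $\cO(T)\otimes E$, with $T$ acting on the first factor, and this module has no higher $T$-cohomology \cite[I.4.7]{Jan}. The source is thus effaceable in positive degrees. It is therefore a universal $\delta$-functor, and the two morphisms agree.
\end{proof}

\subsection{A criterion for decomposition}

\begin{theorem}\label{thm:criterion}
Let $E$ be a unipotent $T$-module. Suppose that $s\colon S\to N^\bl(E)$ is a morphism of complexes of $\cO_X$-modules such that $\diff\circ s$ is a quasi-isomorphism. Then $\fD(E)\simeq\CE(E)$ in the derived category of $\cO_X$-modules.
\end{theorem}
\begin{proof}
By Prop.~\ref{prop:local}, over $X_i$ the morphism $\Phi_E\circ s$ induces the same map on cohomology sheaves as $\zeta_{i,E}\circ\diff\circ s$. This map is bijective, by Lemma \ref{lem:cartier} and the hypothesis. Hence $\Phi_E\circ s$ is an isomorphism, and $\fD(E)\simeq S\simeq\CE(E)$.
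\end{proof}

Let $G$, $\mu$, $M$ and $U$ be as in Sec.~\ref{sec:pbw}. A \textbf{$(G,\mu)$-structure} on $(X,D)$ is an $M$-torsor $\cM$ with an isomorphism $T\cong\cM\times^MU$ of vector bundles. Given one, put $\cW_\nu=\cM\times^ML_M(\nu)$. For a representation $V$ of $G$, the bundle $E_V=\cM\times^MV$ is a $T$-module. It is unipotent, as one sees by filtering $V$ by the weights of $\mu$.

\begin{theorem}\label{thm:structure}
Suppose that $(X,D)$ has a $(G,\mu)$-structure. If $\lam$ is small and $V=L(\lam)$, then
\[
\fD(E_V)\;\simeq\;\CE(E_V)\;\simeq\;\bigoplus_{w\in\MW}\cW_{w\cdot\lam}[-\ell(w)].
\]
\end{theorem}
\begin{proof}
The functor $\cM\times^M(-)$ is exact and commutes with direct sums and tensor operations. It sends $\diff\colon N^\bl(U,V)\to\CE(\fu,V)$ to $\diff\colon N^\bl(E_V)\to\CE(E_V)$. Apply it to Thm.~\ref{thm:section}, and use Thm.~\ref{thm:criterion}.
\end{proof}

\begin{corollary}\label{cor:constant}
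If $(X,D)$ has a $(G,\mu)$-structure and $p\geq h$, then $F_*\Omega^\bl\simeq\bigoplus_q\Omega^q[-q]$. In particular, this holds in each of the following cases:
\begin{enumerate}
\item $\Omega^1$ is a tensor product of bundles of ranks $a$ and $b$, with $a+b\leq p$;
\item $\Omega^1$ is the symmetric square of a bundle of rank $g$, with $2g<p$.
\end{enumerate}
\end{corollary}
\begin{proof}
Take $\lam=0$ in Thm.~\ref{thm:structure}. The differential of $\CE(\cO_X)$ is zero. For (1) take $G=\GL_{a+b}$ and $M=\GL_a\times\GL_b$. For (2) take $G=\mathrm{GSp}_{2g}$ and the Siegel Levi subgroup.
\end{proof}

\section{Degeneration for Shimura varieties}\label{sec:shimura}

\subsection{Integral models}
Fix a Shimura variety of Hodge type, with neat level that is hyperspecial at $p$. Write $G$ for the corresponding reductive group over $\Z_p$. Let $\cX$ be a smooth projective toroidal compactification of its canonical model over $\WW$, whose boundary $\cD$ is a relative strict normal crossings divisor. Let $(X,D)$ be the special fiber.

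There is a faithful representation $\Lambda$ of $G$ over $\Z_p$, and a family of tensors $s_\alpha$ on $\Lambda$ whose stabilizer is $G$. The Hodge cocharacter $\mu$ is minuscule and has weights $0$ and $1$ on $\Lambda_\WW$. For any representation $V$, let $\Fil^iV$ be the sum of the $\mu$-weight spaces of weight at least $i$. Let $P$ be the parabolic subgroup that preserves these filtrations.

Let $\cH$ be the canonical extension to $\cX$ of the first de Rham cohomology of the universal abelian scheme. It has a Hodge subbundle $\Fil^1$ and an integrable logarithmic connection $\nabla$. We use the following facts, and no others.
\begin{enumerate}
\item[(S1)] There are horizontal tensors $\mathbf s_\alpha$ on $\cH$ such that $(\cH,\mathbf s_\alpha,\Fil^1)$ is \'etale locally isomorphic to $(\Lambda,s_\alpha,\Fil^1)$. So $\cH$ comes from a $G$-torsor $\cG$ with a connection and a reduction to $P$. Let $\cM$ be the induced $M$-torsor.
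\item[(S2)] The Kodaira--Spencer map from the logarithmic tangent bundle to $\cM\times^M\fu$ is an isomorphism, where $\fu=\fg/\mathrm{Lie}\,P$.
\item[(S3)] $\cH$ is a logarithmic $F$-crystal. For each local Frobenius lift $\tilde F$ on the $p$-adic completion of $(\cX,\cD)$, there is a horizontal map $\varphi\colon\tilde F^*\cH\to\cH$, and the maps for two lifts are related by Taylor's formula. After inverting $p$, the map $\varphi$ preserves the $\mathbf s_\alpha$. It is divisible by $p$ on $\tilde F^*\Fil^1$, and $\varphi(\tilde F^*\cH)+p^{-1}\varphi(\tilde F^*\Fil^1)=\cH$.
\end{enumerate}
Away from the boundary, see \cite[\S\S1.5, 2.3]{Kis} and \cite{Lov}. For the compactification and the extension over the boundary, see \cite[\S\S1.3, 4.1, 4.3]{MP}, and also \cite{FC,Lan} in the Siegel and PEL cases. Along the boundary, (S2) reduces to the same statement in characteristic zero \cite{Mum}. Indeed, the determinant of the Kodaira--Spencer map can vanish only along components of $\cD$, and these are flat over $\WW$.

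By (S2), the pair $(X,D)$ has a $(G_k,\mu)$-structure. A representation $V$ of $G_k$ gives a filtered bundle $\cV=\cG\times^GV$ on $X$ with a connection. For $V=L(\lam)$ this is $\cV_\lam$.

In a local trivialization of the $P$-torsor, we have $\nabla=d+A$ with $A\in\Omega^1\otimes\fg$. The component of $A$ in $\fg_{-1}$ is the Kodaira--Spencer map. Hence $\gr\cV=E_V$, and the Hodge filtration of the de Rham complex satisfies
\begin{equation}\label{eq:gr}
\gr\dR(\cV)=\CE(E_V).
\end{equation}

\subsection{Frobenius periodicity}
Because $G_k$ is defined over $\Fp$, base change along the Frobenius of $k$ takes a representation $V$ to a representation $V^\sigma$. Define $\sigma\lam$ by $L(\lam)^\sigma\cong L(\sigma\lam)$. Then $\sigma$ is induced by an automorphism of finite order of the based root datum, so it permutes the small weights.

For $V=\Lambda_k$, the next result is the familiar description of a Fontaine--Faltings module in terms of the inverse Cartier transform \cite{OV,LSZ}. We check that it holds for all $V$.

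\begin{proposition}\label{prop:periodic}
For every finite-dimensional representation $V$ of $G_k$, there is an isomorphism of connections $C^{-1}(E_V)\cong\cG\times^GV^\sigma$.
\end{proposition}
\begin{proof}
Let $\cG_0=\cM\times^MG$ over $X$, so that $E_V=\cG_0\times^GV$. The action of $T$ on $E_V$ comes from an action on $\cG_0$ that does not depend on $V$. The pullback $F^*\cG_0$ is again a $G$-torsor, and $F^*E_V=F^*\cG_0\times^GV^\sigma$. So Construction \ref{con:cartier} produces a single $G$-torsor $\cG'$ with connection such that
\[
C^{-1}(E_V)=\cG'\times^GV^\sigma\qquad\text{for all }V.
\]
Since $G$ is the stabilizer of the $s_\alpha$, it suffices to find a horizontal isomorphism $C^{-1}(\gr\cH)\to\cH|_X$ that carries $F^*\gr\mathbf s_\alpha$ to $\mathbf s_\alpha$.

Choose the lifts $\tilde F_i$ over $\WW$. Let $\varphi_i$ be the maps of (S3), and write $\varphi_i(x)$ for $\varphi_i(\tilde F_i^*x)$. Over $X_i$, define
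\[
\Psi_i\colon F^*\gr\cH\longrightarrow\cH|_X
\]
to be the reduction of $\varphi_i$ on $\gr^0$, and the reduction of $\varphi_i/p$ on $\gr^1$. By (S3), this is well defined and surjective, and hence an isomorphism. We make three verifications.

\emph{Tensors.} By (S1), we may \'etale locally split the Hodge filtration so that the $\mathbf s_\alpha$ have weight zero. Then $\Psi_i$ is the reduction of $\varphi_i\circ\tilde F_i^*\mu(p)^{-1}$. Both factors preserve the tensors.

\emph{Connections.} Horizontality of $\varphi_i$ says that $\nabla\varphi_i(x)=p\,(\zeta_i\otimes\varphi_i)(\nabla x)$, where $\zeta_i=\tilde F_i^*/p$ is now taken over $\WW$. So $\Psi_i(F^*x)$ is horizontal for $x\in\gr^0$. For $x\in\gr^1$, dividing by $p$ gives
\[
\nabla\Psi_i(F^*x)=\sum_a\zeta_i(\xi_a)\otimes\Psi_i(F^*\theta_ax).
\]
Since $\theta$ vanishes on $\gr^0$, we conclude that $\nabla\Psi_i=\Psi_i\nabla_i$.

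\emph{Gluing.} As $p>2$, the number $p^m/m!$ is divisible by $p^2$ for $m\geq2$. Taylor's formula therefore reads
\[
\varphi_j(x)\equiv\varphi_i(x)+p\,(h_{ij}\otimes\varphi_i)(\nabla x)\pmod{p^2}.
\]
It follows that $\Psi_j=\Psi_i\circ\bigl(1+\sum_ah_{ij}(\xi_a)F^*\theta_a\bigr)$. The cocharacter $\mu$ has only two weights on $\Lambda$, so $c_m=0$ on $\gr\cH$ for $m\geq2$. Hence $\Psi_j=\Psi_ig_{ij}$, and the $\Psi_i$ glue.
\end{proof}

\subsection{The main theorem}

\begin{theorem}\label{thm:main}
Let $\lam$ be a small weight.
\begin{enumerate}
\item $F_*\dR(\cV_{\sigma\lam})\simeq\bigoplus_{w\in\MW}\cW_{w\cdot\lam}[-\ell(w)]$.
\item The Hodge spectral sequences of $\cV_\lam$ and of $\cV_\lam(-D)$ degenerate at the first page. In total degree $m$, these pages are $\bigoplus_wH^{m-\ell(w)}(X,\cW_{w\cdot\lam})$ and $\bigoplus_wH^{m-\ell(w)}(X,\cW_{w\cdot\lam}(-D))$ respectively.
\item Let $L$ be a line bundle such that $L-\Delta$ is ample for some $\Q$-divisor $\Delta$ supported on $D$ with coefficients in $[0,1)$. Then $H^j(X,\cW_{w\cdot\lam}\otimes L^{-1})=0$ whenever $j+\ell(w)<d$.
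\end{enumerate}
\end{theorem}
\begin{proof}
Statement (1) is Thm.~\ref{thm:structure} combined with Prop.~\ref{prop:periodic}.

For the other two statements we use an inequality, in the manner of D.~Arapura \cite{Ara}. For a line bundle $K$, put
\[
b^m(\lam,K)=\sum_{w\in\MW}\dim H^{m-\ell(w)}(X,\cW_{w\cdot\lam}\otimes K).
\]
Let $B$ be a divisor with $0\leq B\leq(p-1)D$. Give $K^p=F^*K$ its canonical connection, and give $\cO(B)$ the connection $d$. We claim that
\begin{equation}\label{eq:key}
b^m(\lam,K)\;=\;\dim H^m_\dR\bigl(X,\cV_{\sigma\lam}\otimes K^p(B)\bigr)\;\leq\;b^m\bigl(\sigma\lam,K^p(B)\bigr).
\end{equation}
For $B=0$, the equality follows from (1) and the projection formula, since $k$ is perfect. The residues of $\cV_{\sigma\lam}\otimes K^p$ are nilpotent by Lemma \ref{lem:cartier}. So Lemma \ref{lem:residue} gives the equality for every $B$.

For the inequality, give $K^p(B)$ the trivial filtration. By \eqref{eq:gr} and Thm.~\ref{thm:structure}, the graded complex of the middle de Rham complex is quasi-isomorphic to
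\[
\bigoplus_w\cW_{w\cdot\sigma\lam}\otimes K^p(B)\,[-\ell(w)].
\]
So the right side of \eqref{eq:key} is the dimension of the first page of its Hodge spectral sequence, in total degree $m$. This proves the claim.

(2) Take $(K,B)=(\cO,0)$, or $(K,B)=(\cO(-D),(p-1)D)$. In both cases $K^p(B)=K$, with the connection $d$. Hence
\[
b^m(\lam,K)\leq b^m(\sigma\lam,K)\leq b^m(\sigma^2\lam,K)\leq\cdots .
\]
Since $\sigma$ has finite order, all of these are equalities. Thus \eqref{eq:key} is an equality at every point of the orbit of $\lam$. Applied to $\sigma^{-1}\lam$, it says that the first page and the abutment have the same dimension.

(3) For $s\geq0$, put $K_s=L^{-p^s}(\lfloor p^s\Delta\rfloor)$. Then $K_0=L^{-1}$. Also $K_{s+1}=K_s^p(B_s)$, where $B_s=\lfloor p^{s+1}\Delta\rfloor-p\lfloor p^s\Delta\rfloor$ lies between $0$ and $(p-1)D$. By \eqref{eq:key},
\[
b^m(\lam,L^{-1})\leq b^m(\sigma^s\lam,K_s)\qquad\text{for all }s.
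\]
Choose $r>0$ such that $r\Delta$ is integral, and let $A$ be the ample line bundle $L^r(-r\Delta)$. Then $K_s$ is the tensor product of $A^{-\lfloor p^s/r\rfloor}$ with one of finitely many line bundles. The weight $\sigma^s\lam$ also takes finitely many values. By Serre duality and Serre vanishing, $b^m(\sigma^s\lam,K_s)=0$ for all $m<d$ once $s$ is large.
\end{proof}

\subsection{Consequences and an example}\label{sec:cons}
Let $\omega=\det\Fil^1$ be the Hodge line bundle. It equals $\cW_\chi$ for a character $\chi$ of $M$. When $D$ is empty, $\omega$ is ample. In the Siegel and PEL cases, with a projective cone decomposition, there is an effective divisor $D'$ supported on $D$ such that $\omega^r(-D')$ is ample for all large $r$. See \cite[V.5.8]{FC}, \cite[7.3.3.4]{Lan} and \cite{LS3}. In all these cases, every positive power of $\omega$ satisfies the hypothesis of Thm.~\ref{thm:main}(3).

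The following two deductions are those of Lan and Suh \cite{LS1,LS2,LS3}. What is new is the range of primes.

\begin{corollary}
Assume that $\omega$ satisfies the hypothesis of Thm.~\ref{thm:main}(3). Suppose that $\lam$, and $\lam+w^{-1}\chi$ for every $w\in\MW$, are small. Let $\cV_{\lam,\WW}$ be the bundle on $\cX$ attached to the Weyl module of highest weight $\lam$. Then $H^m_\dR(\cX,\cV_{\lam,\WW})$ is zero for $m<d$, and is torsion-free for $m=d$.
\end{corollary}
\begin{proof}
We have $\cW_{w\cdot\lam}=\cW_{w\cdot(\lam+w^{-1}\chi)}\otimes\omega^{-1}$. So statements (2) and (3) of Thm.~\ref{thm:main} give $H^m_\dR(X,\cV_\lam)=0$ for $m<d$. The Weyl module reduces to $L(\lam)$, by \ref{A:kostant}. The groups $H^m=H^m_\dR(\cX,\cV_{\lam,\WW})$ are finitely generated over $\WW$, and the result follows from the exact sequences
\[
0\to H^m/p\to H^m_\dR(X,\cV_\lam)\to H^{m+1}[p]\to0.\qedhere
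\]
\end{proof}

Now consider the Siegel variety of genus $g\geq2$ and level $N\geq3$ prime to $p$. Let $\EE=\Fil^1$, and let $\EE_\kappa$ be its Schur bundle of weight $\kappa=(\kappa_1\geq\dots\geq\kappa_g)$. The cusp forms of weight $\kappa$ are the sections of $\EE_\kappa(-D)$.

\begin{corollary}
Suppose that $\kappa_g\geq g+2$ and $\kappa_1+\kappa_2-2\kappa_g\leq p-2g$. Then $H^j(X,\EE_\kappa(-D))=0$ for $j>0$, and every cusp form of weight $\kappa$ over $k$ lifts to $\WW$. In particular, this holds for every scalar weight at least $g+2$ when $p>2g$.
\end{corollary}
\begin{proof}
Put $\lam_i=\kappa_i-\kappa_g$ and $a=\kappa_g-g-1\geq1$. The largest value of $\langle\lam+\rho,\alpha^\vee\rangle$ is $\lam_1+\lam_2+2g-1$, so $\lam$ is small. We have $\gr^0\cH=\EE^\vee$, and $L_M(\lam)$ is both a Weyl module and an induced module by \ref{A:kostant}. Hence $\cW_\lam=\EE_\lam^\vee$.

Thm.~\ref{thm:main}(3), with $w=1$ and $L=\omega^a$, gives $H^j(X,\EE_\lam^\vee\otimes\omega^{-a})=0$ for $j<d$. The canonical bundle of $X$ is $\omega^{g+1}(-D)$, so Serre duality gives the asserted vanishing. By Nakayama's lemma, $H^1(\cX,\EE_\kappa(-\cD))=0$. Reduction modulo $p$ is therefore surjective on sections.
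\end{proof}

\begin{example}\label{ex:sharp}
Let $X$ be the compactified modular curve of a fixed level $N\geq3$. The small weights are $0\leq\lam\leq p-2$. Take instead $\lam=p$, so that $L(\lam)=L(1)^{(1)}$. Then $\cV_\lam=F^*\cH$ with its canonical connection, and the Higgs field is zero. The first page of the Hodge spectral sequence contains $H^0(X,\omega^p)$, whose dimension grows linearly with $p$.

On the other hand, $F_*\dR(F^*\cH)=\cH\otimes F_*\Omega^\bl$ has cohomology sheaves $\cH$ and $\cH\otimes\omega^2$. These are extensions of the line bundles $\omega^{-1}$, $\omega$ and $\omega^3$. So the dimension of the de Rham cohomology is bounded independently of $p$. The spectral sequence therefore fails to degenerate for all large $p$.
\end{example}

\appendix
\section{Recollections on modular representations}\label{app:rep}
We use the notation of Sec.~\ref{sec:diff}.
\begin{enumerate}
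\renewcommand{\labelenumi}{\theenumi}
\renewcommand{\theenumi}{(A\arabic{enumi})}
\item\label{A:vector} \emph{Vector groups} \cite{CPSK}, \cite[I.4.27]{Jan}. For $p$ odd, there is a $\GL(\fu)$-equivariant isomorphism of algebras
\[
H^*(U,k)\cong\ext\Bigl(\bigoplus_{i\geq0}\fu^{*(i)}\Bigr)\otimes\Sym\Bigl(\bigoplus_{i\geq1}\fu^{*(i)}\Bigr).
\]
The exterior generators have cohomological degree $1$ and the symmetric generators have cohomological degree $2$. Each copy of $\fu^{*(i)}$ has polynomial degree $p^i$.
\item\label{A:link} \emph{Linkage} \cite[II.6.17, II.7.3]{Jan}. Every $M$-module is naturally the direct sum, over linkage classes, of its largest submodules all of whose composition factors have highest weight in the given class. The projections onto these summands are exact functors. The dot action of $W_M$ is the same for $\rho$ as for $\rho_M$, because $\rho-\rho_M$ is $W_M$-invariant.
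\item\label{A:steinberg} \emph{Steinberg's theorem} \cite[II.3.16]{Jan}. Suppose that $0\leq\langle\nu,\alpha^\vee\rangle<p$ for all simple roots $\alpha$ of $M$, and that $\beta$ is $M$-dominant. Then $L_M(\nu)\otimes L_M(\beta)^{(1)}\cong L_M(\nu+p\beta)$.
\item\label{A:kostant} \emph{Kostant's theorem} \cite{FP,PT,UGA}. If $\lam$ is small, then
\[
H^i(\fu,L(\lam))\cong\bigoplus_{w\in\MW,\ \ell(w)=i}L_M(w\cdot\lam)
\]
as $M$-modules. Moreover, $L(\lam)$ and each $L_M(w\cdot\lam)$ coincide with the Weyl module and the induced module of the same highest weight \cite[II.5.6]{Jan}.
\end{enumerate}

\section{Residues and twists by the boundary}
The following lemma is standard; see \cite[\S2]{EV} and \cite{Hara}.

\begin{lemma}\label{lem:residue}
Let $N$ be a vector bundle on $(X,D)$ with an integrable logarithmic connection whose residues are nilpotent. If $0\leq B\leq(p-1)D$, then $\dR(N)\to\dR(N(B))$ is a quasi-isomorphism.
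\end{lemma}
\begin{proof}
Let $D_1$ be a component of $D$ whose coefficient $b$ in $B$ is positive. By induction, it suffices to show that $\dR(N(B))/\dR(N(B-D_1))$ is acyclic. This is a local question. Choose coordinates adapted to $D$ in which $D_1$ is given by $x=0$, and let $\iota$ be contraction with $x\,\partial/\partial x$. On the quotient, $\nabla\iota+\iota\nabla$ acts as $\mathrm{Res}_{D_1}(N)-b$. This operator is invertible, because the residue is nilpotent and $0<b<p$. The quotient thus has a null-homotopic automorphism, so it is acyclic.
\end{proof}

\begin{thebibliography}{99}
\small
\bibitem{AS} P.~Achinger and J.~Suh, \emph{Some refinements of the Deligne--Illusie theorem}, Algebra Number Theory 17 (2023).
\bibitem{Ara} D.~Arapura, \emph{Kodaira--Saito vanishing via Higgs bundles in positive characteristic}, J.~Reine Angew. Math. 755 (2019).
\bibitem{BL} B.~Bhatt and J.~Lurie, \emph{Absolute prismatic cohomology}, arXiv:2201.06120.
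\bibitem{CdH} A.~Cabrera and M.~del Hoyo, \emph{Geometric differentiation of simplicial manifolds}, arXiv:2602.09885.
\bibitem{CPSK} E.~Cline, B.~Parshall, L.~Scott and W.~van der Kallen, \emph{Rational and generic cohomology}, Invent. Math. 39 (1977).
\bibitem{DI} P.~Deligne and L.~Illusie, \emph{Rel\`evements modulo $p^2$ et d\'ecomposition du complexe de de Rham}, Invent. Math. 89 (1987).
\bibitem{Dim} M.~Dimitrov, \emph{Galois representations modulo $p$ and cohomology of Hilbert modular varieties}, Ann. Sci. \'Ec. Norm. Sup. 38 (2005).
\bibitem{EV} H.~Esnault and E.~Viehweg, \emph{Lectures on vanishing theorems}, Birkh\"auser, 1992.
\bibitem{Fal} G.~Faltings, \emph{Crystalline cohomology and $p$-adic Galois-representations}, in Algebraic analysis, geometry, and number theory, Johns Hopkins Univ. Press, 1989.
\bibitem{FC} G.~Faltings and C.-L.~Chai, \emph{Degeneration of abelian varieties}, Springer, 1990.
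\bibitem{FP} E.~Friedlander and B.~Parshall, \emph{Cohomology of infinitesimal and discrete groups}, Math. Ann. 273 (1986).
\bibitem{Hara} N.~Hara, \emph{A characterization of rational singularities in terms of injectivity of Frobenius maps}, Amer. J. Math. 120 (1998).
\bibitem{Ill} L.~Illusie, \emph{R\'eduction semi-stable et d\'ecomposition de complexes de de Rham \`a coefficients}, Duke Math. J. 60 (1990).
\bibitem{Jan} J.~C.~Jantzen, \emph{Representations of algebraic groups}, 2nd ed., Amer. Math. Soc., 2003.
\bibitem{Kis} M.~Kisin, \emph{Integral models for Shimura varieties of abelian type}, J. Amer. Math. Soc. 23 (2010).
\bibitem{LSZ} G.~Lan, M.~Sheng and K.~Zuo, \emph{Nonabelian Hodge theory in positive characteristic via exponential twisting}, Math. Res. Lett. 22 (2015).
\bibitem{Lan} K.-W.~Lan, \emph{Arithmetic compactifications of PEL-type Shimura varieties}, Princeton Univ. Press, 2013.
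\bibitem{LS1} K.-W.~Lan and J.~Suh, \emph{Liftability of mod $p$ cusp forms of parallel weights}, Int. Math. Res. Not. (2011).
\bibitem{LS2} K.-W.~Lan and J.~Suh, \emph{Vanishing theorems for torsion automorphic sheaves on compact PEL-type Shimura varieties}, Duke Math. J. 161 (2012).
\bibitem{LS3} K.-W.~Lan and J.~Suh, \emph{Vanishing theorems for torsion automorphic sheaves on general PEL-type Shimura varieties}, Adv. Math. 242 (2013).
\bibitem{Lov} T.~Lovering, \emph{Filtered $F$-crystals on Shimura varieties of abelian type}, arXiv:1702.06611.
\bibitem{MP} K.~Madapusi Pera, \emph{Toroidal compactifications of integral models of Shimura varieties of Hodge type}, Ann. Sci. \'Ec. Norm. Sup. 52 (2019).
\bibitem{MT} A.~Mokrane and J.~Tilouine, \emph{Cohomology of Siegel varieties with $p$-adic integral coefficients and applications}, Ast\'erisque 280 (2002).
\bibitem{Mum} D.~Mumford, \emph{Hirzebruch's proportionality theorem in the non-compact case}, Invent. Math. 42 (1977).
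\bibitem{OV} A.~Ogus and V.~Vologodsky, \emph{Nonabelian Hodge theory in characteristic $p$}, Publ. Math. IH\'ES 106 (2007).
\bibitem{Pet} A.~Petrov, \emph{Non-decomposability of the de Rham complex and non-semisimplicity of the Sen operator}, arXiv:2302.11389.
\bibitem{PT} P.~Polo and J.~Tilouine, \emph{Bernstein--Gelfand--Gelfand complexes and cohomology of nilpotent groups over $\Z_{(p)}$ for representations with $p$-small weights}, Ast\'erisque 280 (2002).
\bibitem{Pri} J.~P.~Pridham, \emph{Unifying derived deformation theories}, Adv. Math. 224 (2010).
\bibitem{Rog} C.~L.~Rogers, \emph{Higher differentiation via higher formal groupoids}, arXiv preprint, December 2025.
\bibitem{UGA} University of Georgia VIGRE Algebra Group, \emph{On Kostant's theorem for Lie algebra cohomology}, Contemp. Math. 478 (2009).
\end{thebibliography}

\end{document}
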